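\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Pn}{{\mathcal P}^n}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\enorm}[1]{\Vert #1\Vert}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\bd}{\operatorname{bd}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\LE}{\mathrm{G}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\labelenumi}{\rm \roman{enumi})}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

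\begin{document}

\title[The number and the shape of lattice polytopes]
{Notes on the number and the shape of lattice polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, up to unimodular equivalence, the number of $n$-dimensional
lattice polytopes with exactly $l$ interior lattice points is
$\exp\big((\alpha_n+o(1))\,l^{(n-1)/(n+1)}\big)$ for a constant $\alpha_n>0$.
The same formula counts the lattice polytopes of volume at most $l$. This is
Arnold's counting problem of 1980, for which the order of magnitude of the
exponent was found by B\'ar\'any and Vershik.

We also carry the limit shape theorem of B\'ar\'any, Sinai and Vershik from the
plane to all dimensions: almost all lattice polytopes in a large dilate of a
convex body are close to a convex subset of maximal affine surface area, and
this maximum determines the logarithm of their number asymptotically.

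The same method shows that the largest number of vertices of a lattice polytope
of volume at most $V$ is asymptotic to a constant times $V^{(n-1)/(n+1)}$.
\end{abstract}

\maketitle

\section{Introduction}
By $\Pn$, $n\geq 2$, we denote the family of $n$-dimensional convex polytopes in
$\R^n$ with vertices in $\Z^n$. Two of them are equivalent if an affine
automorphism of $\Z^n$ maps one onto the other. We write $\LE(S)$ for the number
of integral points in a set $S$. For $P\in\Pn$ the numbers $\LE(k\,P)$,
$k\in\N$, are the values of the Ehrhart polynomial $\LE(s,P)$, which has degree
$n$ and leading coefficient $\vol(P)$.

In their study of the roots of these polynomials, Bey, Henk and Wills \cite{bhw}
sorted lattice polytopes into the classes
$\Pn(l)=\{P\in\Pn:\LE(\inter P)=l\}$. For $P\in\Pn(l)$, $l\geq 1$, one has
\begin{equation}
  \frac{n\,l+1}{n!}\leq \vol(P)\leq \mathrm{c}_n\,l .
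\label{eq:volume}
\end{equation}
The lower bound is sharp \cite{bhw}. For the upper bound, with a constant
depending only on $n$, see \cite{hensley,lz,pikhurko}, and \cite{lttz} for recent
work in dimension three. It implies that $\Pn(l)$ consists of finitely many
equivalence classes \cite{lz}. Results of this kind describe the extreme members
of $\Pn(l)$. In this paper we ask how many members there are, and what a typical
lattice polytope looks like.

\begin{definition}
Let $p_n(l)$, $l\geq1$, be the number of equivalence classes in $\Pn(l)$. Let
$N_n(V)$ be the number of equivalence classes of polytopes $P\in\Pn$ with
$\vol(P)\leq V$, and let $F_n(V)$ be the largest number of vertices of such a
polytope. Throughout we put
\[
  \beta=\frac{n-1}{n+1}.
\]
\end{definition}

The problem of determining the growth of $N_n(V)$ is due to Arnold
\cite{arnold}, who found the order of $\log N_2(V)$ up to a factor $\log V$.
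Konyagin and Sevast'yanov \cite{ks} extended his upper bound to all dimensions.
The logarithmic factor was removed by B\'ar\'any and Pach \cite{bp} in the plane
and by B\'ar\'any and Vershik \cite{bv} in general. Their theorem and the theorem
of Andrews \cite{andrews} (see also \cite{dillon}) state that
\begin{equation}
  \log N_n(V)\leq C\,V^{\beta},\qquad F_n(V)\leq C\,V^{\beta},
  \qquad V\geq 1/n!.
\label{eq:bv}
\end{equation}
Here and below $C$ stands for positive constants which depend only on $n$. The
exponent is best possible, since by a result of B\'ar\'any and Larman \cite{bl}
the number of vertices of the convex hull of the integral points in the ball of
radius $k$ about the origin has order $k^{n\beta}$. We refer to \cite{survey} for
a survey. To our knowledge it has remained open, even for $n=2$, whether
$V^{-\beta}\log N_n(V)$ converges. Our first theorem settles this, and it also
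counts the polytopes in $\Pn(l)$.

\begin{theorem}
For every $n\geq 2$ there is a constant $\alpha_n>0$ such that
\[
  \lim_{l\to\infty}\frac{\log p_n(l)}{l^{\beta}}
  =\lim_{V\to\infty}\frac{\log N_n(V)}{V^{\beta}}=\alpha_n .
\]
\label{thm:number}
\end{theorem}

Compared with this number, the polytopes which are extreme with respect to the
volume or to the roots are very rare.

\begin{proposition}
Let $\eps>0$. Only $\exp(o(l^\beta))$ equivalence classes in $\Pn(l)$ consist of
polytopes $P$ such that $|\vol(P)-l|>\eps\,l$ or $\LE(s,P)$ has a root of norm
greater than $\eps$.
\label{prop:roots}
\end{proposition}

Next we turn to the shape. For a convex body $K\subset\R^n$, i.e., a compact
convex set with interior points, let $\mathcal P(K)=\{P\in\Pn:P\subset K\}$.
Vershik asked whether most members of $\mathcal P(k\,K)$ look alike for large
$k$. For a square this was confirmed by B\'ar\'any \cite{barany95}, Sinai
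\cite{sinai} and Vershik \cite{vershik}. B\'ar\'any \cite{barany97} then proved
that for every planar $K$ the limit shape is the convex subset of largest affine
perimeter. These proofs use that a polygon is determined by its edge vectors,
which can be chosen almost independently. That approach extends to zonotopes
\cite{bbl}, but we know of no limit theorem for general lattice polytopes in any
dimension $n\geq 3$.

The affine surface area of a convex body $L$ is
\[
  \Omega(L)=\int_{\bd L}\kappa(x)^{1/(n+1)}\,\mathrm{d}\mathcal H^{n-1}(x),
\]
where $\kappa$ is the Gauss curvature, which exists almost everywhere. For
lower-dimensional $L$ we put $\Omega(L)=0$. By the affine isoperimetric
inequality, $\Omega(L)/\vol(L)^\beta$ is largest for ellipsoids, and $\Omega$ is
upper semicontinuous in the Hausdorff metric (cf.~\cite{lutwak},
\cite[Section 10.5]{schneider}). Hence
\[
  \Omega^*(K)=\max\{\Omega(L): L\subset K \text{ a convex body}\}
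\]
exists. Let $\mathcal M(K)$ be the set of bodies attaining this maximum.

\begin{theorem}
For every $n\geq 2$ there is a constant $\gamma_n>0$ such that the following
holds for each convex body $K\subset\R^n$.
\begin{enumerate}
\item $\displaystyle\lim_{k\to\infty}k^{-n\beta}\log\#\mathcal P(k\,K)
  =\gamma_n\,\Omega^*(K)$.
\item For every $\eps>0$ there is a $\delta>0$ such that, for large $k$, all but
  a fraction $\exp(-\delta\,k^{n\beta})$ of the polytopes $P\in\mathcal P(k\,K)$
  have the property that $k^{-1}P$ is within Hausdorff distance $\eps$ of a
  member of $\mathcal M(K)$.
\end{enumerate}
\label{thm:shape}
\end{theorem}

Thus there is a single limit shape whenever the maximizer is unique. In the plane
this is always so, and $\gamma_2=3\,(\zeta(3)/(4\zeta(2)))^{1/3}$
\cite{barany97}. In every dimension $\mathcal M(K)=\{K\}$ if $K$ is an ellipsoid
or, more generally, a body of elliptic type \cite{elliptic}. We do not decide
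whether the maximizer is unique for all $K$ when $n\geq3$, and our method does
not give the values of the constants.

The proofs apply equally to the number of vertices.

\begin{theorem}
For every $n\geq2$ there are constants $\alpha_n',\gamma_n'>0$ with the following
properties.
\begin{enumerate}
\item $\displaystyle\lim_{V\to\infty}V^{-\beta}F_n(V)=\alpha_n'$.
\item For each convex body $K$ the largest number of vertices of a polytope
  $P\in\mathcal P(k\,K)$ is $(\gamma_n'\,\Omega^*(K)+o(1))\,k^{n\beta}$. For the
  polytopes attaining it, the distance from $k^{-1}P$ to $\mathcal M(K)$ tends
  to $0$.
\end{enumerate}
\label{thm:vertices}
\end{theorem}

For $n=2$, part i) is due to B\'ar\'any and Tokushige \cite{bt} and part ii) to
B\'ar\'any and Prodromou \cite{bpr}.

The idea of the proofs is as follows. We cut the boundaries of many large lattice
polytopes into pieces which are close to paraboloids. Then we use automorphisms
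of the lattice to assemble copies of these pieces into polytopes of any larger
scale. A piece fits at a new place if the lattice looks nearly the same there,
and the equidistribution of horospheres in the space of lattices guarantees that
the pieces and the places occur with the same frequencies.

Theorem \ref{thm:number} does not follow from Theorem \ref{thm:shape}, because
polytopes of a given volume may be very oblong with respect to the lattice
(cf.~\cite{bt}). To cover this case we dilate the long and the short directions
at different rates. The local comparison with paraboloids is modelled on the
characterization of affine surface area by Ludwig and Reitzner \cite{lr}. The use
of horospheres for local lattice point problems is familiar from the work of
Elkies and McMullen \cite{em} and of Marklof and Str\"ombergsson \cite{ms}.

Section 2 contains basic estimates for lattice points in convex position. In
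Section 3 we reduce the counting to pieces of a paraboloid, and in Section 4 we
compare different scales. Theorem \ref{thm:shape} is proved in Section 5, and
Theorem \ref{thm:number} and Proposition \ref{prop:roots} in Section 6. The two
parts of Theorem \ref{thm:vertices} are obtained along the way.

\section{Lattice points in convex position}
We put $d=n-1$, so that $(n+1)\beta=d$ and $2\beta=d\,(1-\beta)$. The Lebesgue
measure of $Z\subset\R^d$ is denoted by $|Z|$, and $Q=[-1/2,1/2]^d$. A
\emph{grid} $\Gamma$ is a translate of a lattice in $\R^n$, and $\det\Gamma$ is
the determinant of that lattice. A $\Gamma$-polytope is a non-empty polytope, of
any dimension, with vertices in $\Gamma$. We identify it with its set of
vertices.

All arguments are given in two versions at once. For a non-empty finite family
$\cF$ of finite sets let
\[
  \size(\cF)=\log\#\cF \qquad\text{or}\qquad \size(\cF)=\max_{X\in\cF}\#X ,
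\]
and accordingly let $\Phi(V)=\log N_n(V)$ or $\Phi(V)=F_n(V)$. The first version
leads to Theorems \ref{thm:number} and \ref{thm:shape}, the second to Theorem
\ref{thm:vertices}.

A \emph{contact element} is a pair $(x,u)\in\R^n\times S^{n-1}$. We regard it as
the point $x$ together with the halfspace $H(x,u)=\{y:u\cdot y\geq u\cdot x\}$.
In this way affine bijections act continuously on contact elements. Let $\cX$ be
a bounded set of contact elements. A set $X\subset\Gamma$ is called
\emph{$\cX$-admissible} if for each $x\in X$ there is a $u$ with $(x,u)\in\cX$
and $X\cap H(x,u)=\{x\}$. Let $E(\cX,\Gamma)\geq0$ be the size of the family of
all $\cX$-admissible sets. For a bounded set $A\subset\R^n$ we write
\[
  E(A,\Gamma)=E(A\times S^{n-1},\Gamma),\qquad
  e(A,\Gamma)=(\det\Gamma)^\beta E(A,\Gamma).
\]
In this case the non-empty admissible sets are the $\Gamma$-polytopes with
vertices in $A$.

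\begin{lemma}
Let $\Gamma$ be a grid and $K$ a convex body.
\begin{enumerate}
\item $E(\cX,\Gamma)$ is monotone and subadditive in $\cX$, and
  $E(g\cX,g\Gamma)=E(\cX,\Gamma)$ for every affine bijection $g$.
\item Let $O_1,\dots,O_t\subset\R^n$ be pairwise disjoint. If every
  $(x,u)\in\cX_i$ satisfies $x\in K$ and $K\cap H(x,u)\subset O_i$, then
  $\sum_i E(\cX_i,\Gamma)\leq E(K,\Gamma)$.
\item If $K\cap\Gamma$ affinely spans $\R^n$ and $V\geq\vol(K)/\det\Gamma$, then
\[
  E(K,\Gamma)\leq\Phi(V)+C\log(2+V)\leq C\,V^\beta .
\]
\end{enumerate}
\label{lem:basic}
\end{lemma}

\begin{proof}
An $(\cX_1\cup\cX_2)$-admissible set is the union of an $\cX_1$-admissible and an
$\cX_2$-admissible set. The rest of i) is clear.

In ii) let $X_i$ be $\cX_i$-admissible. Then $X_i\subset K\cap O_i$, and the
halfspace belonging to a point of $X_i$ misses all the other sets $X_{i'}$. So
$\bigcup X_i$ is in convex position, and it determines the disjoint sets $X_i$.

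For iii) we note that $V\geq 1/n!$, and that $N=\#(K\cap\Gamma)\leq n!\,V+n$ by
Blichfeldt's inequality \cite{blichfeldt}. Take a subset of $K\cap\Gamma$ in
convex position. Adding at most $n+1$ points, each outside the current affine
hull, we obtain an $n$-dimensional $\Gamma$-polytope in $K$. Each such polytope
arises from at most $(N+1)^{n+1}$ subsets. Each equivalence class has at most
$N^{n+1}$ members in $K$, because an affine map is determined by the images of
$n+1$ affinely independent vertices. Now \eqref{eq:bv} gives iii).
\end{proof}

A sequence of lattices $\Lambda_j$ is \emph{fine} if their Euclidean covering
radii tend to $0$. If convex sets $P_j$ converge to a convex body $K$, then
\begin{equation}
  \lim_{j\to\infty}\#(P_j\cap\Lambda_j)\det\Lambda_j
  =\lim_{j\to\infty}\#(\inter P_j\cap\Lambda_j)\det\Lambda_j=\vol(K).
\label{eq:riemann}
\end{equation}
Families $\cG_j$ of polytopes \emph{converge} to $K$ if the largest Hausdorff
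distance between $K$ and a member of $\cG_j$ tends to $0$.

\begin{lemma}
Let $(\Lambda_j)$ be fine, and let $\cG_j$ be families of $\Lambda_j$-polytopes
in a fixed ball with $(\det\Lambda_j)^\beta\size(\cG_j)\to a>0$. Then, along a
subsequence, there are subfamilies with the same limit $a$ which converge to a
convex body.
\label{lem:selection}
\end{lemma}

\begin{proof}
The non-empty compact convex subsets of the ball form a compact metric space. We
cover it by sets of diameter at most $\rho_j$, where $\rho_j\to0$ so slowly that
the logarithm of their number is $o((\det\Lambda_j)^{-\beta})$. We keep the part
of $\cG_j$ of largest size lying in one of these sets. Along a subsequence these
parts converge to a compact convex set. If it had volume $0$, then Lemma
\ref{lem:basic} iii), applied to its parallel bodies, would give $a=0$.
\end{proof}

For a Borel set $B\subset\bd K$ let
$\Omega(K,B)=\int_B\kappa^{1/(n+1)}\,\mathrm{d}\mathcal H^{d}$. We use the
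following standard facts (cf.~\cite{schneider}). A convex function $f$ has a
second order Taylor expansion almost everywhere, and its Hessian $\nabla^2f$ is
locally integrable. The measure $\Omega(K,\cdot)$ is invariant under volume
preserving affine maps. If $B$ is the graph of $f$ over $Z\subset\R^d$, then
\begin{equation}
  \Omega(K,B)=\int_Z(\det\nabla^2f)^{1/(n+1)} .
\label{eq:graph}
\end{equation}
Finally, $\int_B\kappa\,\mathrm{d}\mathcal H^d$ is at most the measure of the
spherical image of $B$.

The next lemma will dispose of the flat and the singular parts of the boundary.

\begin{lemma}
Let $(\Lambda_j)$ be fine. For a compact set $B\subset\R^n$ let
\[
  \overline e(B)=\inf_O\,\limsup_{j\to\infty}e(O,\Lambda_j),
\]
where $O$ runs through the bounded open sets containing $B$. If $K$ is a convex
body and $B\subset\bd K$, then $\overline e(B)\leq C\,\Omega(K,B)$.
\label{lem:remainder}
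\end{lemma}

\begin{proof}
By Lemma \ref{lem:basic}, $\overline e$ is monotone and finitely subadditive, and
\begin{equation}
  \overline e(B)\leq C\,\vol(\conv B)^\beta .
\label{eq:hull}
\end{equation}
We cut $B$ into finitely many small compact pieces which overlap in
$\mathcal H^d$-null sets. So we may assume that, in suitable orthonormal
coordinates, $\bd K$ is near $B$ the graph of a convex Lipschitz function
$f:\R^d\to\R$, and that $B$ lies over a compact set $Z_0$. For compact
$Z\subset\R^d$ let $\overline e(Z)$ be the value of $\overline e$ on the graph of
$f$ over $Z$.

First we show that
\begin{equation}
  \overline e(Z)\leq c\,|Z|^{1-\beta}\quad\text{for all compact }Z\subset Z_0,
\label{eq:small}
\end{equation}
where $c$ depends on $f$ and $Z_0$. For small $r>0$ consider the points
$z\in r\Z^d$ for which $z+rQ$ meets $Z$. Their number $N_r$ satisfies
$N_r\,r^d\to|Z|$. With the unit vectors $e_i$ let
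\[
  t_z=\sum_{i=1}^d\big(f(z+d\,r\,e_i)-2f(z)+f(z-d\,r\,e_i)\big)\geq0 .
\]
The cube $z+rQ$ lies in $\conv\{z\pm d\,r\,e_i\}$. Hence on this cube $f$ exceeds
a supporting affine function at $z$ by at most $t_z$, and the graph lies in a
prism of volume $r^d\,t_z$. Along each of the $O(r^{1-d})$ relevant lines of
direction $e_i$ the non-negative second differences telescope to $O(r)$. Thus
$\sum t_z=O(r^{2-d})$, and \eqref{eq:hull} and H\"older's inequality give
\[
  \overline e(Z)\leq C\sum_z(r^dt_z)^\beta
  \leq C\,N_r^{1-\beta}\Big(r^d\sum_z t_z\Big)^\beta
  \leq c\,(N_r\,r^d)^{1-\beta}.
\]
Letting $r\to0$ proves \eqref{eq:small}.

Now let $\delta>0$. The function
$\omega_\delta=\det(\nabla^2f+\delta I)^{1/(n+1)}$ is positive and locally
integrable. Let $z$ be a Lebesgue point of $\omega_\delta$ at which $f$ has a
second order expansion, and consider the ellipsoids
\[
  Z(z,r)=\{z+\xi:\xi^\intercal(\nabla^2f(z)+\delta I)\,\xi\leq r^2\}.
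\]
Their measure is a constant multiple of $r^d\omega_\delta(z)^{-(n+1)/2}$. For
small $r$ the function $f$ exceeds its tangent at $z$ by at most $r^2$ on
$Z(z,r)$, and so
\[
  \overline e(Z(z,r))\leq C\,(r^2|Z(z,r)|)^\beta
  \leq C\,|Z(z,r)|\,\omega_\delta(z)\leq C\int_{Z(z,r)}\omega_\delta .
\]
For fixed $z$ these ellipsoids are homothetic, so Vitali's covering theorem
applies. It yields finitely many disjoint ones in the $\delta$-neighbourhood
$Z_\delta$ of $Z_0$ whose interiors cover $Z_0$ up to a compact set of
arbitrarily small measure. With \eqref{eq:small} we obtain
$\overline e(Z_0)\leq C\int_{Z_\delta}\omega_\delta$. We let $\delta\to0$ and use
\eqref{eq:graph}.
\end{proof}

\section{Pieces of a paraboloid}
We fix $\eps\in(0,1)$ and $m\in\{1,\dots,n\}$, and we put
\[
  \eta=(\eps/16)^2,\qquad \tau=\eta^2/(8d),\qquad W=\{0\}^{n-m}\times\R^m .
\]
Later $W$ will be spanned by the directions in which our polytopes are longest.
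For Theorem \ref{thm:shape} only $m=n$ is needed. Points of $\R^n$ are written as
$(\xi,y)\in\R^d\times\R$, and $q(\xi)=\enorm{\xi}^2/2$.

\begin{definition}
A chart $\chi=(\phi,f,Z)$ of a convex body $K$ consists of the following data.
The map $\phi$ is linear with $|\det\phi|=1$ and $\phi W=W$. The graph of the
convex function $f$ is the lower boundary of $\phi^{-1}K$ over the interior of
its projection to $\R^d$. The set $Z$ is a compact subset of this interior with
$|Z|>0$. We require that $f$ is differentiable at the points of $Z$ and that for
some $r_0>0$
\begin{equation}
  |f(z+\xi)-f(z)-\nabla f(z)\cdot\xi-q(\xi)|\leq\tau\enorm{\xi}^2,
  \qquad z\in Z,\ \enorm{\xi}\leq r_0 .
\label{eq:chart}
\end{equation}
The trace of $\chi$ is the set $\{\phi(z,f(z)):z\in Z\}$. An atlas is a finite,
possibly empty, family of charts whose traces are disjoint and cover $\bd K$ up
to a set of $\Omega(K,\cdot)$-measure at most $\eps$.
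\end{definition}

\begin{lemma}
Every convex body $K$ has an atlas. The sum $S=\sum_\chi|Z_\chi|$ over its charts
satisfies $|S-\Omega(K)|\leq C\eps\,(1+\Omega(K))$.
\label{lem:atlas}
\end{lemma}

\begin{proof}
At $\Omega(K,\cdot)$-almost every point $x$ the boundary has a second order
expansion with $\kappa(x)>0$, and the tangent space does not contain $W$. The
latter holds because $S^{n-1}\cap W^\perp$ is a null set. At such a point we
choose $v_n\in W$ pointing into the interior of $K$. In the tangent space we
choose a basis $v_1,\dots,v_d$ which is orthonormal for the second fundamental
form relative to $v_n$, and whose last $m-1$ vectors lie in $W$. Replacing these
vectors by $\lambda v_1,\dots,\lambda v_d,\lambda^2v_n$ we may assume that the
matrix $\phi$ with these columns has determinant $\pm1$. Then $\phi W=W$, and $f$
has Hessian $I$ at the point corresponding to $x$.

This Hessian depends continuously on $\phi$. So \eqref{eq:chart} holds at that
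point with a rational $r_0$ and with $\phi$ taken from a fixed countable dense
subset of $\{\phi:|\det\phi|=1,\ \phi W=W\}$. In this way almost all of $\bd K$
is covered by countably many Borel sets, one for each pair $(\phi,r_0)$. We make
them disjoint, keep finitely many and pass to large compact subsets. This gives
an atlas. By \eqref{eq:chart} the eigenvalues of $\nabla^2f$ lie in
$[1-2\tau,1+2\tau]$ almost everywhere on $Z$, and the estimate for $S$ follows
from \eqref{eq:graph}.
\end{proof}

For a chart $\chi$, a point $z\in Z$ and $r>0$ we define the affine map
\[
  \psi_{z,r}(\xi,y)=\phi\big(z+r\xi,\ f(z)+r\,\nabla f(z)\cdot\xi+r^2y\big).
\]
It multiplies volumes by $r^{n+1}$ and depends continuously on $z\in Z$. For all
small $r$, uniformly in $z$, the lower boundary of $\psi_{z,r}^{-1}K$ over $2Q$ is
the graph of a convex function $f_{z,r}\geq0$ with
\begin{equation}
  |f_{z,r}-q|\leq d\,\tau=\eta^2/8\quad\text{on }2Q,
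\label{eq:close}
\end{equation}
and the upper boundary over $2Q$ lies above the height $n$.

By $(\xi,y,p)$ we denote the contact element with point $(\xi,y)$ and halfspace
$\{(\xi',y'):y'\leq y+p\cdot(\xi'-\xi)\}$. We shall work with the two open sets
\begin{align*}
 \cU&=\{(\xi,y,p):\enorm{\xi}_\infty<\tfrac12+\eta,\ \ |y-q(\xi)|<\eta,\ \
   \enorm{p-\xi}<\eta\},\\
 \cV&=\{(\xi,y,p):\enorm{\xi}_\infty<\tfrac12+2\eta,\ \ |y-q(\xi)-3\eta|<2\eta,\ \
   \enorm{p-\xi}<2\eta\}.
\end{align*}
Copies of $\cU$ will cover the boundary of $K$, and copies of $\cV$ will be
packed inside $K$. For $\cX\in\{\cU,\cV\}$ and a lattice $\Lambda$ we form the
normalized mean
\[
  M_\chi(\cX,r,\Lambda)=\frac{(\det\Lambda)^\beta}{r^d\,|Z|}
  \int_Z E(\psi_{z,r}\cX,\Lambda)\,\mathrm{d}z .
\]
The integrand is bounded, and it is lower semicontinuous because $\cX$ is open.

\begin{lemma}
Let an atlas of $K$ be given. For all sufficiently small $r$ the following holds.
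\begin{enumerate}
\item Every lattice $\Lambda$ satisfies
\[
  \sum_\chi|Z_\chi|\,M_\chi(\cV,r,\Lambda)\leq(1+\eps)^d\,e(K,\Lambda).
\]
\item If $(\Lambda_j)$ is fine and the families $\cG_j$ of $\Lambda_j$-polytopes
  converge to $K$, then for all large $j$
\[
  (\det\Lambda_j)^\beta\size(\cG_j)
  \leq\sum_\chi|Z_\chi|\,M_\chi(\cU,r,\Lambda_j)+C\eps .
\]
\end{enumerate}
\label{lem:local}
\end{lemma}

\begin{proof}
i) Let $(\xi,y,p)\in\cV$. By \eqref{eq:close} the point $(\xi,y)$ belongs to
$\psi_{z,r}^{-1}K$. Consider the cap which the halfspace of $(\xi,y,p)$ cuts from
this body. Let $(\xi',y')$ be a point of the cap with $\xi'\in2Q$, and put
$\rho=\enorm{\xi'-\xi}$. From
\[
  q(\xi')-\eta\leq y'<q(\xi)+5\eta+p\cdot(\xi'-\xi)
\]
we get $\rho^2/2<6\eta+2\eta\rho$, hence $\rho<6\sqrt\eta$. It follows that
$\enorm{\xi'}_\infty<(1+\eps)/2<1$ and $0\leq y'\leq n$. Since the cap is convex,
it has no points with $\xi'\notin2Q$. So each contact element in
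$\psi_{z,r}\cV$ has its point in $K$ and cuts from $K$ a cap contained in
\[
  O_{\chi,z}=\psi_{z,r}\big(\inter((1+\eps)Q)\times[0,n]\big).
\]
For each chart we choose, by averaging, a translate $G_\chi$ of
$(1+\eps)\,r\,\Z^d$ with
\[
  \sum_{z\in G_\chi\cap Z_\chi}E(\psi_{z,r}\cV,\Lambda)\geq
  ((1+\eps)r)^{-d}\int_{Z_\chi}E(\psi_{z,r}\cV,\Lambda)\,\mathrm{d}z .
\]
The sets $O_{\chi,z}$, $z\in G_\chi\cap Z_\chi$, of one chart are disjoint. They
lie within distance $O(r)$ of its trace, so for small $r$ those of different
charts are disjoint as well. Lemma \ref{lem:basic} ii) gives the assertion.

ii) Let $p$ be a subgradient of $f_{z,r}$ at $\xi\in Q$. For a unit vector $v$
and $s=\eta/2$, \eqref{eq:close} yields
\[
  s\,p\cdot v\leq f_{z,r}(\xi+sv)-f_{z,r}(\xi)\leq s\,\xi\cdot v+s^2/2+\eta^2/4 ,
\]
and so $\enorm{p-\xi}<\eta$. Call $(x,u)$ a support element of $K$ if $u$ is an
outer normal of $K$ at $x\in\bd K$. We have shown that $\psi_{z,r}\cU$ contains
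all support elements at the points of the relatively open set
\[
  B_{\chi,z}=\{\phi(\xi,f(\xi)):\xi\in\inter(z+rQ)\}\subset\bd K .
\]

For $w\in rQ$ let $J(w)$ be the set of pairs $(\chi,z)$ with
$z\in(w+r\Z^d)\cap Z_\chi$. Let $B(w)$ be the compact set which remains when the
sets $B_{\chi,z}$, $(\chi,z)\in J(w)$, are removed from $\bd K$. If
$O\supset B(w)$ is open, then $O\times S^{n-1}$ and the sets $\psi_{z,r}\cU$,
$(\chi,z)\in J(w)$, form an open cover of the support elements of $K$. Limits of
support elements of members of $\cG_j$ are support elements of $K$. Hence for
large $j$ all members of $\cG_j$ are admissible for the union of this cover. By
subadditivity and Lemma \ref{lem:remainder}, the positive part of
\[
  (\det\Lambda_j)^\beta\Big(\size(\cG_j)
  -\sum_{(\chi,z)\in J(w)}E(\psi_{z,r}\cU,\Lambda_j)\Big)-C\,\Omega(K,B(w))
\]
tends to $0$ for each $w$. It is uniformly bounded by Lemma \ref{lem:basic} iii),
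so its mean over $w\in rQ$ also tends to $0$. The mean of the normalized sum over
$J(w)$ is $\sum_\chi|Z_\chi|M_\chi(\cU,r,\Lambda_j)$.

It remains to bound the mean of $\Omega(K,B(w))$. For $\xi\in Z_\chi$ the point
$\phi(\xi,f(\xi))$ is removed with probability at least
$r^{-d}|Z_\chi\cap(\xi+rQ)|$. By Lebesgue's density theorem this tends to $1$ as
$r\to0$, for almost all $\xi$. Hence the mean is at most $2\eps$ for small $r$.
\end{proof}

\section{Change of scale}
Let $Y$ be the space of all lattices in $\R^m$ of a given determinant, with its
$\mathrm{SL}_m(\R)$-invariant probability measure $\mu$. For $\theta\in\R^{m-1}$
and $r>0$ consider the linear maps of $\R^{m-1}\times\R$ given by
\[
  S_\theta(\xi,y)=(\xi,\,y+\theta\cdot\xi),\qquad
  A_r(\xi,y)=r^{1/m}(\xi,\,y/r).
\]
We need the equidistribution of expanding horospheres, a well-known consequence
of mixing (see \cite[Proposition 2.2.1]{km} or \cite[Section 5]{ms}). For $m=1$
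the space $Y$ is a point and there is nothing to prove.

\begin{theorem}
Let $\Delta\in Y$, and let $\theta$ be a random vector in $\R^{m-1}$ with an
absolutely continuous distribution. Then the distribution of $A_rS_\theta\Delta$
converges weakly to $\mu$ as $r\to0$.
\label{thm:horo}
\end{theorem}

A sequence of lattices $\Lambda_j=h_1\Z\times\dots\times h_n\Z$, with
$h_1\geq\dots\geq h_n>0$ depending on $j$, is said to be \emph{of type $m$} if
\[
  h_1\to0,\qquad h_{n-m+1}=\dots=h_n,\qquad h_n/h_i\to0\ \text{ for }i\leq n-m .
\]
Such a sequence is fine. For $T\geq1$ let
\[
  D_T=\diag\big(T^{-1}I_{n-m},\ T^{-(m+1)/m}I_m\big),\qquad \det D_T=T^{-(n+1)} .
\]
The following lemma is the central step. It is essential that $j_0$ does not
depend on $T$.

\begin{lemma}
Let $(\Lambda_j)$ be of type $m$. Let $\chi=(\phi,f,Z)$ and
$\tilde\chi=(\tilde\phi,\tilde f,\tilde Z)$ be charts of convex bodies such that
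$\phi$ and $\tilde\phi$ induce the same map on $\R^n/W$. Then for every
sufficiently small $r$ there is a $j_0$ such that for all $j\geq j_0$ and all
$T\geq1$
\[
  M_\chi(\cU,r,\Lambda_j)\leq
  (1+\eps)\,M_{\tilde\chi}(\cV,r/T,D_T\Lambda_j)+C\eps .
\]
\label{lem:transplant}
\end{lemma}

\begin{proof}
The translation by $3\eta\,e_n$ maps the closure of $\cU$ into $\cV$. So there is
a $\sigma>0$ such that $g\,\cU+b\subset\cV$ whenever all entries of the matrix
$g-I$ and of the vector $b-3\eta\,e_n$ have absolute value less than $\sigma$.
We split $Y$ into Borel sets $Y_0,Y_1,\dots,Y_t$ with $\mu$-null boundaries as
follows. The set $Y_0$ has measure less than $\eps$. Each $Y_i$, $i\geq1$, has
positive measure and is so small that any of its lattices is mapped onto any
other by a matrix whose entries differ from those of $I_m$ by less than $\sigma$.

Let $z\in Z$ and $\tilde z\in\tilde Z$. The linear parts of $\psi_{z,r}$ and of
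$D_T^{-1}\tilde\psi_{\tilde z,r/T}$ preserve $W$ and induce the same map on
$\R^n/W$. Hence they have the form
\[
  L=\begin{pmatrix}L_0&0\\ L_1&L_2\end{pmatrix},\qquad
  \tilde L=\begin{pmatrix}L_0&0\\ \tilde L_1&\tilde L_2\end{pmatrix}
\]
with $m\times m$ blocks $L_2$, $\tilde L_2$. Let $\theta(z)$ consist of the last
$m-1$ coordinates of $-\nabla f(z)$, let $\phi_W$ be the restriction of $\phi$ to
$W$, and use the same notation for $\tilde\chi$. Then
\begin{align*}
  \Delta(z)&:=r^{(m+1)/m}L_2^{-1}\Z^m=A_r\,S_{\theta(z)}\,\phi_W^{-1}\Z^m,\\
  \tilde\Delta(\tilde z)&:=r^{(m+1)/m}\tilde L_2^{-1}\Z^m
   =A_{r/T}\,S_{\tilde\theta(\tilde z)}\,\tilde\phi_W^{-1}\Z^m .
\end{align*}
Since $|\det\phi_W|=|\det\tilde\phi_W|$, all these lattices have the same
determinant, and we take it as the determinant defining $Y$.

Adding two instances of \eqref{eq:chart} shows that
\[
  (\nabla f(z)-\nabla f(z'))\cdot(z-z')\geq(1-2\tau)\enorm{z-z'}^2
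\]
for $z,z'\in Z$ at distance at most $r_0$. So the restriction of $\nabla f$ to
$Z$ has locally a Lipschitz inverse. Therefore, if $z$ and $\tilde z$ are chosen
uniformly at random, then $\theta(z)$ and $\tilde\theta(\tilde z)$ have
absolutely continuous distributions. By Theorem \ref{thm:horo} we have, for all
small $r$, all $T\geq1$ and $1\leq i\leq t$,
\begin{equation}
\begin{split}
  \mathrm{Prob}\big(\Delta(z)\in Y_0\big)&<\eps,\\
  \mathrm{Prob}\big(\Delta(z)\in Y_i\big)&\leq
  (1+\eps)\,\mathrm{Prob}\big(\tilde\Delta(\tilde z)\in Y_i\big).
\end{split}
\label{eq:prob}
\end{equation}

We fix such an $r$. Then $L$ and $L^{-1}$ are bounded uniformly in $z$. We claim
that for all large $j$, uniformly in $T$, $z$ and $\tilde z$,
\begin{equation}
  E(\psi_{z,r}\cU,\Lambda_j)\leq E(\tilde\psi_{\tilde z,r/T}\cV,D_T\Lambda_j)
\label{eq:compare}
\end{equation}
whenever $\Delta(z)$ and $\tilde\Delta(\tilde z)$ lie in the same $Y_i$, $i\geq1$.

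In this case there is an $R\in\mathrm{GL}_m(\Z)$ such that the entries of
$g_2=\tilde L_2^{-1}R\,L_2$ are within $\sigma$ of those of $I_m$. Let $B$ be any
$m\times(n-m)$ matrix whose $k$-th column lies in $(h_n/h_k)\Z^m$ for each $k$.
Then the middle factor in
\[
  g=\tilde L^{-1}\begin{pmatrix}I&0\\ RB&R\end{pmatrix}L
  =\begin{pmatrix}I&0\\ g_2\,L_2^{-1}(B-B_0)\,L_0&g_2\end{pmatrix},
  \qquad B_0=(R^{-1}\tilde L_1-L_1)L_0^{-1},
\]
is an automorphism of $\Lambda_j$. Hence $g\,L^{-1}\Lambda_j=\tilde L^{-1}\Lambda_j$.
We choose $B$ nearest to $B_0$. As $h_n/h_k\to0$ for $k\leq n-m$, and as $g_2$,
$L_2^{-1}$, $L_0$ are bounded, all entries of $g-I$ are less than $\sigma$ in
absolute value once $j$ is large. (For $m=n$ we simply have $g=g_2$.)

The grids $\Gamma=\psi_{z,r}^{-1}\Lambda_j$ and
$\tilde\Gamma=\tilde\psi_{\tilde z,r/T}^{-1}D_T\Lambda_j$ are translates of
$L^{-1}\Lambda_j$ and $\tilde L^{-1}\Lambda_j$. So the vectors $b$ with
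$g\Gamma+b=\tilde\Gamma$ form a translate of $g\,L^{-1}\Lambda_j$. The covering
radius of this lattice tends to $0$ uniformly, and for large $j$ we can choose
$b$ within $\sigma$ of $3\eta\,e_n$. Then
\[
  E(\cU,\Gamma)=E(g\,\cU+b,\tilde\Gamma)\leq E(\cV,\tilde\Gamma),
\]
which is \eqref{eq:compare}.

By Lemma \ref{lem:basic} iii) we also have
$E(\psi_{z,r}\cU,\Lambda_j)\leq C\,r^d(\det\Lambda_j)^{-\beta}$ for all $z\in Z$
and large $j$. We use this bound when $\Delta(z)\in Y_0$ and \eqref{eq:compare}
otherwise. On account of \eqref{eq:prob} we get
\begin{multline*}
  \frac1{|Z|}\int_ZE(\psi_{z,r}\cU,\Lambda_j)\,\mathrm{d}z\\
  \leq\frac{1+\eps}{|\tilde Z|}\int_{\tilde Z}
  E(\tilde\psi_{\tilde z,r/T}\cV,D_T\Lambda_j)\,\mathrm{d}\tilde z
  +C\eps\,r^d(\det\Lambda_j)^{-\beta}.
\end{multline*}
Since $(\det D_T\Lambda_j)^\beta(r/T)^{-d}=(\det\Lambda_j)^\beta r^{-d}$, this is
the assertion.
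\end{proof}

\begin{proposition}
Let $(\Lambda_j)$ be of type $m$. Let $\cG_j$ be families of
$\Lambda_j$-polytopes which converge to a convex body $K$, and suppose that
$(\det\Lambda_j)^\beta\size(\cG_j)\to a$.
\begin{enumerate}
\item For every $\delta>0$ there is a $j$ such that
  $e(K,D_T\Lambda_j)\geq a-\delta$ for all $T\geq1$.
\item If $m=n$, then every convex body $\tilde K$ satisfies
\[
  a\,\Omega(\tilde K)\leq\Omega(K)\,\liminf_{k\to\infty}e(\tilde K,k^{-1}\Z^n).
\]
\end{enumerate}
\label{prop:scale}
\end{proposition}

\begin{proof}
Given $\eps$, we choose an atlas of $K$ and put $S=\sum|Z_\chi|$. Then we choose
a small $r$, and after that a large $j$. We apply Lemma \ref{lem:local} ii), then
Lemma \ref{lem:transplant} with $\tilde\chi=\chi$, and then Lemma
\ref{lem:local} i) with $r/T$ in place of $r$. This gives
\[
  a\leq(1+\eps)^n\,e(K,D_T\Lambda_j)+C\eps\,(1+S)\quad\text{for all }T\geq1 .
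\]
In view of Lemma \ref{lem:atlas}, i) follows by taking $\eps$ small.

For ii) we also choose an atlas of $\tilde K$ and put
$\tilde S=\sum|Z_{\tilde\chi}|$. Since $W=\R^n$, Lemma \ref{lem:transplant}
applies to every pair $\chi,\tilde\chi$. We add these inequalities with the
weights $|Z_\chi|\,|Z_{\tilde\chi}|$ and obtain in the same way
\[
  a\,\tilde S\leq(1+\eps)^n\,S\,e(\tilde K,D_T\Lambda_j)+C\eps\,(1+S)\,\tilde S
  \quad\text{for all }T\geq1 .
\]
Here $D_T\Lambda_j$ runs through all lattices $k^{-1}\Z^n$ with $k\geq1/h_n$. We
take the lower limit as $T\to\infty$, which is finite by Lemma
\ref{lem:basic} iii), and then let $\eps\to0$.
\end{proof}

\section{Lattice polytopes in a convex body}

\begin{proof}[Proof of Theorem \ref{thm:shape} and Theorem \ref{thm:vertices} ii)]
We define
\[
  \gamma=\inf_{\tilde K}\ \frac{1}{\Omega(\tilde K)}\,
  \liminf_{k\to\infty}e(\tilde K,k^{-1}\Z^n),
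\]
where $\tilde K$ runs through all convex bodies with $\Omega(\tilde K)>0$. By
Lemma \ref{lem:basic} iii) this number is finite. Taking
$\tilde K\in\mathcal M(K)$ and using monotonicity we get
\begin{equation}
  \liminf_{k\to\infty}e(K,k^{-1}\Z^n)\geq\gamma\,\Omega^*(K).
\label{eq:lower}
\end{equation}

Let $\mathcal K$ be a non-empty closed family of compact convex subsets of $K$,
and let $\mathcal K_k$ be the family of $k^{-1}\Z^n$-polytopes belonging to it.
We give an empty family the size $0$, and we claim that
\begin{equation}
  \limsup_{k\to\infty}k^{-n\beta}\size(\mathcal K_k)
  \leq\gamma\,\max_{L\in\mathcal K}\Omega(L).
\label{eq:upper}
\end{equation}
Let $a$ be the left hand side. It is finite, and we may assume that $a>0$. By
Lemma \ref{lem:selection} it is attained along a sequence $k_j$ by subfamilies
which converge to a convex body $L\in\mathcal K$. The lattices $k_j^{-1}\Z^n$ are
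of type $n$. So Proposition \ref{prop:scale} ii) gives $a\leq\gamma\,\Omega(L)$,
which proves \eqref{eq:upper}.

We apply \eqref{eq:upper} to three families. First let $\mathcal K$ consist of
all compact convex subsets of $K$. Together with \eqref{eq:lower} we obtain
$e(K,k^{-1}\Z^n)\to\gamma\,\Omega^*(K)$. If $K$ is the unit ball, then by
\cite{bl} it contains a subset of $k^{-1}\Z^n$ in convex position whose
cardinality has order $k^{n\beta}$, and all subsets of this set are in convex
position too. Hence $\gamma>0$ in both versions.

Next let $\mathcal K$ consist of the sets of volume $0$. We see that the
polytopes of dimension less than $n$ form a family of size $o(k^{n\beta})$. Thus
\[
  \size(\mathcal P(k\,K))=(\gamma\,\Omega^*(K)+o(1))\,k^{n\beta}.
\]

Finally let $\mathcal K$ consist of the sets at distance at least $\eps$ from
every member of $\mathcal M(K)$. If there are any, then by upper semicontinuity
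the maximum of $\Omega$ on $\mathcal K$ is less than $\Omega^*(K)$. So for some
$\delta>0$ and all large $k$ we have
$\size(\mathcal K_k)\leq\size(\mathcal P(k\,K))-\delta\,k^{n\beta}$. The two
versions of the size now give the two statements, with $\gamma_n=\gamma$ and
$\gamma_n'=\gamma$, respectively.
\end{proof}

\section{Prescribed volume and prescribed interior points}
We start by showing that every large family of lattice polytopes leads to the
situation of Proposition \ref{prop:scale}, for some $m$.

\begin{lemma}
Let $V_j\to\infty$, and let $\cF_j\subset\Pn$ be families of pairwise
inequivalent polytopes of volume at most $V_j$ with
$V_j^{-\beta}\size(\cF_j)\to a>0$. Then, along a subsequence, there are lattices
$\Lambda_j$ of some type $m$ with $\det\Lambda_j=1/V_j$, and families $\cG_j$ of
$\Lambda_j$-polytopes, such that
\begin{enumerate}
\item the members of $\cG_j$ are images of distinct members of $\cF_j$ under
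  affine maps taking $\Z^n$ onto $\Lambda_j$,
\item $V_j^{-\beta}\size(\cG_j)\to a$,
\item the families $\cG_j$ converge to a convex body $K$ with $\vol(K)\leq1$.
\end{enumerate}
\label{lem:boxes}
\end{lemma}

\begin{proof}
Every $P\in\Pn$ is equivalent to a polytope in a box $\prod[0,b_i]$ with integers
$1\leq b_1\leq\dots\leq b_n$ and $\prod b_i\leq C_0\vol(P)$, where $C_0$ depends
only on $n$ \cite{bv}. (One takes as coordinates a basis of the dual lattice
which is reduced with respect to the width of $P$.) For $P\in\cF_j$ we increase
$b_n$ to a real number with $\prod b_i=C_0V_j$. There are at most $(C_0V_j)^{n-1}$
such boxes. So, without changing $a$, we may assume that all members of $\cF_j$
lie in one box.

Suppose that $b_1$ is bounded along a subsequence. We split the integral points
of the box into the $b_1+1$ layers $x_1=\mathrm{const}$. For $n\geq3$, Lemma
\ref{lem:basic} in dimension $n-1$ gives $\size(\cF_j)=O(V_j^{(n-2)/n})$. For
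$n=2$ each layer contains at most two vertices, and $\size(\cF_j)=O(\log V_j)$.
Both bounds contradict $a>0$. Hence $b_1\to\infty$.

We pass to a subsequence along which all ratios $b_i/b_n$ converge, and let $m$
be the number of positive limits. We put $h_i=1/b_i$ for $i\leq n-m$, and we
define $h_{n-m+1}=\dots=h_n$ by $\prod h_i=1/V_j$. Then each product $h_ib_i$ has
a finite positive limit. So the lattices $\Lambda_j=\prod h_i\Z$ are of type $m$
for large $j$, and the maps $\diag(h_1,\dots,h_n)$ take the boxes into a fixed
ball. The images of the members of $\cF_j$ have volume at most $1$, and Lemma
\ref{lem:selection} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:number} for $N_n(V)$, and of Theorem
\ref{thm:vertices} i)]
Let $\alpha=\limsup V^{-\beta}\Phi(V)$. It is finite by \eqref{eq:bv}, and it is
positive by \eqref{eq:lower} and Lemma \ref{lem:basic} iii). We choose a sequence
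$V_j$ along which it is attained, and we apply Lemma \ref{lem:boxes} to systems
of representatives of all classes of volume at most $V_j$. Given $\delta>0$, let
$j$ be as in Proposition \ref{prop:scale} i). Every $V\geq V_j$ can be written as
$V=T^{n+1}V_j=1/\det(D_T\Lambda_j)$ with $T\geq1$. Since $\vol(K)\leq1$, Lemma
\ref{lem:basic} iii) gives for all large $V$
\[
  \Phi(V)+C\log(2+V)\geq E(K,D_T\Lambda_j)\geq(\alpha-\delta)\,V^\beta .
\]
Hence $V^{-\beta}\Phi(V)\to\alpha$.
\end{proof}

From now on the size of a family is the logarithm of its cardinality. In order to
reach a given number of interior points exactly, we cut off a cap and replace it
by a few adjustable layers. For a convex body $K$ let
$K_t=\{x\in K:x_1\leq t\}$. In the next lemma $n=1$ is allowed.

\begin{lemma}
Let $\Lambda_j=h_1\Z\times\dots\times h_n\Z$ with $h_1\geq\dots\geq h_n$ and
$h_1\to0$. Let $P_j$ be $\Lambda_j$-polytopes converging to a convex body $K$.
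Let $l_j\in\N$ satisfy $l_j\det\Lambda_j\to\vol(K_t)$, where
$0<\vol(K_t)<\vol(K)$. Then, along a subsequence, there are
$\Lambda_j$-polytopes $P_j'\to K_t$ and numbers $s_j\to t$ such that $P_j'$ has
exactly $l_j$ interior points in $\Lambda_j$, and $P_j'$ and $P_j$ contain the
same points $x\in\Lambda_j$ with $x_1\leq s_j$.
\label{lem:exact}
\end{lemma}

\begin{proof}
For $n=1$ we move the right endpoint. Let $n\geq2$, and assume that the lemma
holds in dimension $d=n-1$. We omit the index $j$ and write $h=h_1$,
$\Lambda'=h_2\Z\times\dots\times h_n\Z$ and $\nu=1/\det\Lambda'$. Sections
orthogonal to the first axis are regarded as subsets of $\R^d$. Let $F$ be the
section of $K$ at height $t$.

For $s\in h\Z$ let $P^s=\conv\{x\in P\cap\Lambda:x_1\leq s\}$, and let $I(s)$ be
its number of interior lattice points. The function $I$ is non-decreasing. An
interior lattice point of $P^{s+h}$ belongs to $P^s$, so $I(s+h)-I(s)$ is at most
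the number of lattice points on the boundary of $P^s$. This number is $O(\nu)$,
because the fundamental boxes at these points lie within distance $\sqrt n\,h$ of
that boundary. Let $s$ be maximal with $I(s)\leq l-3|F|\nu$. Then $s\to t$ by
\eqref{eq:riemann}, and along a subsequence
\[
  (l-I(s))/\nu\to(1+w)\,|F|\quad\text{for some }w\geq2 .
\]

Put $M=\lfloor w\rfloor+1$, so that $M/2<w<M$. The strictly concave sequences
$1=\lambda_0>\lambda_1>\dots>\lambda_{M+1}=0$ form a convex set. On it the
function $\sum_{i=1}^M\lambda_i^d$ has supremum $M$ and infimum at most $M/2$. So
we can choose a sequence for which it equals $w$. Let $F_i$ be the image of $F$
under the homothety with ratio $\lambda_i$ about a fixed interior point of $F$.

The section $G_0$ of $P^s$ at height $s$ converges to $F$. We choose
$\Lambda'$-polytopes $G_i\to F_i$ for $2\leq i\leq M+1$, where $G_{M+1}$ is a
single point. By \eqref{eq:riemann} the integers
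\[
  l'=l-I(s)-\sum_{i\in\{0,2,\dots,M\}}\#(\inter G_i\cap\Lambda')
\]
satisfy $l'/\nu\to|F_1|$. We apply the induction hypothesis to a slightly
enlarged homothetic copy of $F_1$. Along a subsequence it gives
$\Lambda'$-polytopes $G_1$ with exactly $l'$ interior lattice points, whose limit
is as close to $F_1$ as we wish. Let $P'$ be the convex hull of $P^s$ and the
sets $\{s+i\,h\}\times G_i$, $1\leq i\leq M+1$. Then $P'\to K_t$.

Consider a segment from a vertex $(s-k\,h,v)$ of $P^s$, $k\geq1$, to a point
$(s+i\,h,v')$ with $v'\in G_i$, $i\geq1$. It passes the height $s$ at the point
$(i\,v+k\,v')/(i+k)$. The points $v'$ stay in a compact subset of $\inter F$. If
$k$ remains bounded, then the points $v$ accumulate only in $F$. If $k\to\infty$,
then the weight of $v$ tends to $0$. So the crossing points accumulate only in
$\inter F$, and for large $j$ they all lie in $G_0$. Therefore the part of $P'$
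with $x_1\leq s$ is $P^s$, and the part with $x_1\geq s$ is the convex hull of
the layers $G_0,\dots,G_{M+1}$.

By the strict concavity of the $\lambda_i$, a segment between two of these layers
passes each intermediate height $s+i\,h$ inside $G_i$, provided the limit of
$G_1$ is close enough to $F_1$ and $j$ is large. Hence the section of $P'$ at
height $s+i\,h$ is $G_i$, and the number of interior lattice points of $P'$ is
$I(s)+\sum_{i=0}^M\#(\inter G_i\cap\Lambda')=l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:number} for $p_n(l)$]
Let $\alpha_n=\lim V^{-\beta}\log N_n(V)$. By \eqref{eq:volume} and \eqref{eq:bv}
the numbers $l^{-\beta}\log p_n(l)$ are bounded. Suppose that they tend to $a>0$
along a sequence $l_j$. We apply Lemma \ref{lem:boxes} with
$V_j=\mathrm{c}_nl_j$. By \eqref{eq:riemann} the $\exp((a+o(1))\,l_j^\beta)$
classes selected there have volume $(1+o(1))\,l_j$. Hence $a\leq\alpha_n$.

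For the lower bound let $l_j\to\infty$ be arbitrary, let $0<\eps<1/3$, and put
$V_j=l_j/(1-\eps)$. We apply Lemma \ref{lem:boxes} to all classes of volume at
most $V_j$ and obtain $\Lambda_j$, $\cG_j$ and $K$. The members of $\cG_j$
represent $\exp((\alpha_n+o(1))V_j^\beta)$ classes of volume
$(\vol(K)+o(1))V_j$, and so $\vol(K)=1$. We choose $t'<t$ with
$\vol(K_t)=1-\eps$ and $\vol(K_{t'})=1-2\eps$.

For all large $j$ and every $P\in\cG_j$ there is a $\Lambda_j$-polytope $P'$ in
the $1$-neighbourhood of $K$ which has exactly $l_j$ interior lattice points and
contains the same lattice points with $x_1\leq t'$ as $P$. Indeed, a sequence of
counterexamples would contradict Lemma \ref{lem:exact}.

The polytope $P$ is determined by $P'$ and by
$\conv\{x\in P\cap\Lambda_j:x_1>t'\}$. For large $j$ the latter set lies in a
fixed convex body of volume $3\eps$. By Lemma \ref{lem:basic} iii), each $P'$
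therefore arises from at most $\exp(C\eps^\beta V_j^\beta)$ polytopes $P$.
Moreover, only $O(V_j^{n+1})$ of the polytopes $P'$ belong to one equivalence
class, as their vertices are taken from a set of $O(V_j)$ points. Thus, along a
subsequence,
\[
  \log p_n(l_j)\geq(\alpha_n-C\eps^\beta-o(1))\,V_j^\beta .
\]
Since $\eps$ and the sequence $l_j$ were arbitrary,
$\liminf l^{-\beta}\log p_n(l)\geq\alpha_n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:roots}]
Suppose the opposite. Then Lemma \ref{lem:boxes} applies to the exceptional
classes along some sequence $l_j$, with $V_j=\mathrm{c}_nl_j$. It yields
exceptional polytopes $P_j\in\Pn(l_j)$ whose images are $\Lambda_j$-polytopes
converging to a convex body. From \eqref{eq:riemann} we get
$\vol(P_j)/l_j\to1$ and $\LE(k\,P_j)/\vol(P_j)\to k^n$ for $k=1,\dots,n$. By
interpolation, the monic polynomials $\LE(s,P_j)/\vol(P_j)$ converge to $s^n$,
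and so all their roots tend to $0$. Hence $P_j$ is not exceptional for large $j$,
a contradiction.
\end{proof}

\end{document}
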